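# The postage stamp problem up to a polynomial factor

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $n(h,k)$ be the largest $n$ for which some set of $k$ positive integers represents each of $1,\dots,n$ as a sum of at most $h$ of its elements. Counting gives $n(h,k)<\binom{h+k}{k}$. We prove that this is sharp up to a factor $\min(h,k)^{O(1)}$, uniformly in $h$ and $k$. This determines the exponential growth rate in the three classical regimes ($k$ fixed, $h$ fixed, and $h=k$), where the known bounds were exponentially far apart. We also determine the corresponding rate for circulant graphs of fixed diameter.

## 1. Introduction

The postage stamp problem asks for $n(h,k)$, where summands may be repeated. It goes back to Rohrbach [19] and Stöhr [21], and is Problem C12 in Guy [8]. Write
$$B(h,k)=\binom{h+k}{k},\qquad m=\min(h,k).$$
The elementary bounds are
$$(2e)^{-m}B(h,k)\le\Big(\frac{\max(h,k)}{m}\Big)^{m}\le n(h,k)+1\le B(h,k).\tag{1}$$
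The upper bound counts multisets. For the lower bound put $g=\lfloor\max(h,k)/m\rfloor+1$. Use the set $\{g^i:0\le i<k\}$ if $k\le h$, and $\{ug^i:1\le u<g,\ 0\le i<h\}$ if $h<k$.

### Previous results

**Fixed $k$.** Let $c_k=\liminf_{h\to\infty}n(h,k)/(h/k)^k$. Stöhr [21] proved $c_2=1$, Hofmeister [10] proved $c_3=4/3$, and Mossige [14] proved $c_4\ge2.008$. For large $k$, Mrose's product construction [15] gives $c_k\ge 2^{\lfloor k/4\rfloor}$ (see also [9]), and better small cases raise the base $2^{1/4}$ somewhat. Rødseth's upper bound [17] is $c_k\le (k-1)^{k-2}/(k-2)!$, which has order $e^k/\sqrt k$.

**Fixed $h$.** For large fixed $h$ and $k\to\infty$, Faust and Tait [7] proved
$$\Big(\big(\tfrac{2}{\sqrt3}-\varepsilon\big)\frac kh\Big)^h\le n(h,k)\le\Big(\frac{2}{\sqrt{2\pi e}}+\varepsilon\Big)\frac{k^h}{h!}.$$
Relative to $(k/h)^h$, the two exponential bases are $1.154\ldots$ and $e$.

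**The diagonal.** The Fibonacci bases of Alter and Barnett [3] give $n(k,k)\gg2.618^k$. Mrose's construction improves this when applied to computed small cases; see [6] for a recent account. For example, the value $n(8,8)=3485$ from [5] gives $n(k,k)\gg2.77^k$. The upper bound has base $4$.

**An intermediate range.** Let $F_h(x)$ be the least $k$ with $n(h,k)\ge x$. A.-P. Li [12] obtained
$$F_h(x)\le x^{1/h}\big(h/e+2.32\log\log x+o(h)\big)\qquad(x\ge e^{h^2}).$$
This reaches the counting bound up to a factor $e^{o(h)}$ when $k\ge he^h$ and $\log\log k=o(h)$. That range contains none of the three regimes above.

### New results

**Theorem 1.** *There is an absolute constant $C$ such that, for all $h,k\ge2$,*
$$\frac{1}{\min(h,k)^{C}}\binom{h+k}{k}\le n(h,k)<\binom{h+k}{k}.$$

For very large $k$ we obtain an explicit factor.

**Theorem 2.** *There is an absolute constant $c>0$ such that the following hold for all sufficiently large $h$ and all $k\ge\exp(h^4)$.*

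*(i) There is an undirected circulant graph of degree $k$ and diameter at most $h$ with at least $\dfrac{c}{h\log h}\cdot\dfrac{k^h}{h!}$ vertices.*

*(ii) $n(h,k)\ge\dfrac{c}{h\log h}\cdot\dfrac{k^h}{h!}$.*

Stirling's formula now gives
$$\lim_{k\to\infty}c_k^{1/k}=e,\qquad \lim_{k\to\infty}n(k,k)^{1/k}=4,\qquad F_h(x)=\Big(\frac he+O(\log h)\Big)x^{1/h}\quad(x\ge x_0(h)).$$
Theorem 1 also shows that $n(h,k)$ and $n(k,h)$ differ by a factor of at most $\min(h,k)^C$.

For large fixed diameter $h$ and degree $k\to\infty$, Bevan, Erskine and Lewis [4] constructed circulant graphs of order $(1.20431\,k/h)^h$ and circulant digraphs of order $(1.27378\,k/h)^h$. Theorem 2(i) replaces both constants by $e-o(1)$, which is optimal by counting.

We do not determine the best exponent $C$, nor the exact constants for small fixed $h$ or $k$.

### Method and credit

Our starting point is the treatment of Frobenius numbers by Aliev, Henk and Linke [2]. It has two parts.

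The first, due to Kannan [11], reads representability as a covering by simplices along the lattice
$$\Lambda=\{z\in\mathbb Z^{j}:a_1z_1+\dots+a_jz_j\equiv0\pmod b\}.$$
The sums of at most $h$ of the $a_i$ meet every class modulo $b$ exactly when the $\Lambda$-translates of $\{z\ge0:\sum z_i\le h\}$ cover $\mathbb Z^j$. The second, due to Schinzel [20] and Aliev and Gruber [1], turns a prescribed lattice into one of this form by a large dilation and a bounded perturbation.

General lattice covering theorems such as [13, 16] do not suffice for our problem. Small integers must be represented by small denominations, so we need good coverings at all scales at once. We build them in Sections 2 and 3, using a version for Kannan's lattices of Rogers's step [18] that squares the uncovered density. The initial density comes from a second moment argument with a barrier, a device familiar from branching random walks.

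Section 5 uses dilation and perturbation. The product form of the construction there is that of [4], which uses $d+2$ progressions for diameter $d$. Perturbation allows arbitrarily many. The last step, from a cyclic group to an interval, is as in [12]. All proofs are self-contained.

**Conventions.** Logarithms are natural, and all implied and named constants are absolute. By (1), it suffices to prove Theorem 1 when $m$ exceeds an absolute constant, and we assume this throughout. As $n(h,k)$ is monotone in $k$, we may use sets of at most $k$ elements.

We use *greedy division* in the following form. Suppose that $b_i\in[Xq^i,2Xq^i)$ are positive integers, $j<j'$, and $0\le x<Xq^{j'}$ is an integer. Successive division by $b_{j'-1},\dots,b_j$ gives
$$x=\sum_{i=j}^{j'-1}z_ib_i+x_0,\qquad 0\le z_i<2q,\quad 0\le x_0<b_j.\tag{2}$$

## 2. A lifting lemma

For $T\subset\mathbb Z$, let $\delta(T,b)$ be the proportion of residue classes modulo $b$ that $T$ misses. The next lemma reduces this proportion while passing to a larger modulus. It succeeds for a constant fraction of the possible new moduli, so the new modulus can still be chosen at random.

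**Lemma 3.** *Let $b$ be a positive integer and let $X\ge2b$ be real. Let $T$ be a nonempty set of nonnegative integers of diameter less than $2b$. For at least $X/12$ integers $b'\in[X,2X)$ there is a set*
$$T'\subseteq T+\{ub:u\in\mathbb Z,\ 0\le u\le4b'/b\}$$
*of diameter less than $2b'$ with $\delta(T',b')\le\delta(T,b)^{3/2}$.*

*Proof.* Put $\delta=\delta(T,b)$, $P=T+b\mathbb Z$ and $y=\min T$. For an integer $b'\ge2b$, let $f(b')$ be the density of the $b$-periodic set $\{x:x\notin P,\ x+b'\notin P\}$.

For an integer $y'\in[y+2b,y+3b)$, consider $T'=P\cap[y',y'+2b')$. Each of its elements is $t+ub$ with $t\in T$ and $0<ub<3b+2b'\le4b'$. The class modulo $b'$ of an integer $x\in[y',y'+b')$ is missed by $T'$ exactly when $x\notin P$ and $x+b'\notin P$. So the average of $\delta(T',b')$ over the $b$ choices of $y'$ is $f(b')$, and some choice gives $\delta(T',b')\le f(b')$.

As $b'$ runs through a complete residue system modulo $b$, the mean of $f(b')$ is $\delta^2$. We claim that $f(b')>\delta^{3/2}$ for at most a proportion $5/6$ of the residues.

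- If $\delta=0$, this is trivial.
- If $0<\delta\le2/3$, Markov's inequality bounds the proportion by $\sqrt\delta<5/6$.
- If $\delta>2/3$, put $\alpha=1-\delta>0$. The function $f-(1-2\alpha)$ is nonnegative and has mean $\alpha^2$. Also $\delta^{3/2}\ge1-3\alpha/2$. Markov's inequality bounds the proportion by $\alpha^2/(\alpha/2)<2/3$.

Finally, $[X,2X)$ contains $\lfloor X/b\rfloor\ge X/(2b)$ disjoint complete residue systems. ∎

Suppose that $(T_0,b_0),\dots,(T_r,b_r)$ arise by iterating the lemma, and that $T_0$ meets at least a proportion $\alpha$ of the classes modulo $b_0$. Since $b_{i+1}\ge2b_i$, we have
$$\delta(T_r,b_r)\le\exp\big(-\alpha(3/2)^r\big),\qquad \max T_r\le\max T_0+8b_r.\tag{3}$$

## 3. A random basis

**Proposition 4.** *There is a constant $C_1$ with the following property. Let $m=\min(h,k)$ be sufficiently large and let $k\le\exp(h^5)$. Then there are a set $A$ of positive integers and a real number $Y\ge B(h,k)$ such that:*

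*(a) $|A|\le k+k/h$, and $|A|\le k$ if $h\ge k$;*

*(b) every integer in $[0,Y)$ is a sum of at most $h+C_1(1+h/k)\log m$ elements of $A$;*

*(c) at least $m^{-C_1}Y$ integers in $[0,2mY]$ are sums of at most $h$ elements of $A$.*

The proof occupies this section.

### 3.1. Parameters

Put
$$\theta=\frac hk,\qquad p=\frac{\theta}{1+\theta},\qquad \rho=p^{-\theta}(1-p)^{-1}=(1+\theta)(1+1/\theta)^\theta.$$
Then $1+\theta\le\rho\le e(1+\theta)$. Moreover, $\rho$ increases with $\theta$ and equals $4$ at $\theta=1$.

For an integer $0\le j\le k$ and $s=\lfloor\theta j\rfloor$, we have
$$\frac{p\,\rho^j}{7\sqrt m}\le\binom{s+j}{j}\le\rho^j.\tag{4}$$
Indeed, $s\le(s+j+1)p<s+1$, so $\binom{s+j}{j}p^s(1-p)^j$ is a largest atom of the binomial distribution with parameters $s+j$ and $p$. The variance of this distribution is at most $hk/(h+k)\le m$. By Chebyshev's inequality, that atom lies between $1/(7\sqrt m)$ and $1$. Now use $p\rho^j\le p^{-s}(1-p)^{-j}\le\rho^j$.

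Let $E$ be the least positive integer with $\rho^E\ge4$, and put
$$Q=\rho^E\ge4,\qquad J=\lceil k/E\rceil,\qquad Y=Q^J.$$
By (4), $Y\ge\rho^k\ge B(h,k)$.

If $h\ge k$, then $E=1$, $J=m$ and $\theta\le Q\le6\theta$.

If $h<k$, then $Q<16$. In this case
$$k\log\rho=k\log(1+h/k)+h\log(1+k/h)$$
lies between $h\log4$ and $2h^6$, and so $k/(2h^6)\le E<1+k/h$.

In both cases it follows that
$$J\le2m^6,\qquad h\le mQ,\qquad Q\le16(1+\theta),\qquad pE\lceil\theta\rceil\ge\frac{Q}{64m^5}.\tag{5}$$

### 3.2. Many distinct sums

We choose $J$ *levels*, numbered $0,\dots,J-1$, each a list of $E$ entries. All entries of level $0$ equal $1$. For $i\ge1$, once the earlier levels are known, some rule specifies a set
$$G_i\subseteq\mathbb Z\cap[Q^i,2Q^i),\qquad |G_i|\ge Q^i/12.$$
The entries of level $i$ are then drawn independently and uniformly from $G_i$.

Let $A$ be the set of all entries. Since $|A|\le JE\le k+E-1$, property (a) holds.

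For $1\le l\le J$, let $S_l$ be the set of sums of at most $h$ entries from levels below $l$. By (5),
$$S_l\subseteq[0,2hQ^{l-1}]\subseteq[0,2mQ^l].\tag{6}$$

**Lemma 5.** *There is a constant $C_2$, independent of the rule, such that with probability at least $1/2$ we have $|S_l|\ge m^{-C_2}Q^l$ for all $1\le l\le J$.*

*Proof.* Fix $l$. Consider coefficient vectors $x\in\mathbb Z_{\ge0}^{El}$, indexed by the positions in levels $0,\dots,l-1$. Let $\sigma_i(x)$ be the sum of the coordinates on levels below $i$. Call $x$ *admissible* if
$$\sigma_i(x)\le\theta Ei\quad(1\le i<l),\qquad \sigma_l(x)\le h.$$

*Counting admissible vectors.* Put $j=E(l-1)\le k-1$ and $s=\lfloor\theta j\rfloor$. There are $\binom{s+j}{j}$ vectors on the first $l-1$ levels with coordinate sum at most $s$. Given such a vector, rotate these levels cyclically, cutting at an index $i\in\{0,\dots,l-1\}$ that maximizes $\sigma_i-\theta Ei$. The rotated vector satisfies $\sigma_i\le\theta Ei$ for all $i<l$; this is the usual cycle lemma. Each rotated vector arises at most $J$ times.

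Since $h-s\ge\lceil\theta\rceil$, each rotated vector has at least $E\lceil\theta\rceil$ admissible extensions to level $l-1$. By (4) and (5), the number of admissible vectors is at least
$$\frac{E\lceil\theta\rceil}{J}\cdot\frac{pQ^{l-1}}{7\sqrt m}\ge m^{-O(1)}Q^l.$$
Fix in advance a set $\mathcal X$ of admissible vectors with $m^{-O(1)}Q^l\le|\mathcal X|\le Q^l$. For each $0\le i\le l$, the vectors in $\mathcal X$ have at most $Q^i$ distinct restrictions to the levels below $i$. For $i<l$ this follows from (4), and for $i=l$ from the size of $\mathcal X$.

*Counting collisions.* Say that $x,x'\in\mathcal X$ *collide* if they represent the same integer. Suppose $x\ne x'$, and let $i$ be the highest level on which they differ. Choose a position in that level where they differ, and condition on all other entries of levels at most $i$. At most one value of the remaining entry produces a collision. So the collision probability is at most $12Q^{-i}$, a bound that is trivial for $i=0$.

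For fixed $x$ and $i$, at most $4mQ^i$ such vectors $x'$ can collide with $x$:

- If $h<k$, there are at most $Q^{i+1}\le16Q^i$ candidates in all.
- If $h\ge k$, level $i$ has a single coordinate. A collision forces $|x_i-x_i'|Q^i\le2hQ^{i-1}\le2mQ^i$. This leaves at most $4m$ choices for $x_i'$, and at most $Q^i$ choices for the lower levels.

Let $Z_l$ be the number of ordered colliding pairs, including pairs with $x=x'$. We have shown that $\mathbb EZ_l\le(1+48mJ)|\mathcal X|$. Hence, with probability at least $1-1/(2J)$, we have $Z_l\le2J(1+48mJ)|\mathcal X|$. In that event Cauchy–Schwarz gives
$$|S_l|\ge|\mathcal X|^2/Z_l\ge m^{-O(1)}Q^l.$$
A union bound over $l$ completes the proof. ∎

### 3.3. The rule

Let $b_i$ be the first entry of level $i$. Then $b_0=1$, $2b_i\le Q^{i+1}\le b_{i+1}$ and $b_{i+1}/b_i<2Q$.

Put $\alpha=m^{-C_2}/(6m)$. By (5) we can fix an integer $r=O(\log m)$ with
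$$4^r\ge2m,\qquad \alpha(3/2)^r\ge J\log(4m)+1.\tag{7}$$

For each positive multiple $l$ of $r$ with $l+r<J$, proceed as follows. Once level $l$ has been drawn, choose an interval of $b_l$ consecutive integers containing as many elements of $S_l$ as possible. Let $T_0$ be the set of these elements. By (6), $|T_0|\ge|S_l|/(3m)$.

For $i=1,\dots,r$ in turn, let $G_{l+i}$ be the set of integers $b'$ supplied by Lemma 3 for
$$(T,b,X)=(T_{i-1},\,b_{l+i-1},\,Q^{l+i}).$$
Draw level $l+i$, and let $T_i$ be a set $T'$ that the lemma provides for $b'=b_{l+i}$.

Different values of $l$ govern disjoint sets of levels. On every remaining level $i\ge1$, take $G_i=\mathbb Z\cap[Q^i,2Q^i)$.

Lemma 5 applies to this rule. Fix an outcome satisfying its conclusion. Taking $l=J$ and using (6) gives (c).

### 3.4. Proof of (b)

Call the numbers $j=l+r$ from Section 3.3 *checkpoints*. They are the multiples of $r$ with $2r\le j<J$.

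Fix a checkpoint $j=l+r$. The corresponding set $T_0$ meets at least a proportion $\alpha$ of the classes modulo $b_l$. By (3), (6) and (7),
$$\delta(T_r,b_j)<\tfrac12(4m)^{-J},\qquad T_r\subseteq[0,9b_j].$$
Each element of $T_r$ is a sum of at most $h+8Qr$ elements of $A$.

To reach the missing classes, let
$$U=\Big\{\sum_{i<j}u_ib_i:\ u_i\in\mathbb Z,\ 0\le u_i<\frac{Q}{4m}\Big\}.$$
For $1\le j'\le j$, the partial sums satisfy
$$\sum_{i<j'}u_ib_i\le\frac{Q}{4m}\cdot2b_{j'-1}<Q^{j'}\le b_{j'}.$$
So distinct coefficient vectors give distinct integers in $[0,b_j)$, and
$$|U|\ge\Big(\frac{Q}{4m}\Big)^j\ge\tfrac12(4m)^{-J}b_j.$$
Each element of $U$ uses at most $Q$ summands: if $h\ge k$ then $j\le m$, and if $h<k$ then $U=\{0\}$.

For any integer $x$, the set $x-U$ meets more classes modulo $b_j$ than $T_r$ misses. Thus $x\equiv t+u\pmod{b_j}$ for some $t\in T_r$ and $u\in U$. If $10b_j\le x<11b_j$, then $x=t+u+zb_j$ with $0\le z\le10$. Therefore
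$$\text{every integer in }[10b_j,11b_j)\text{ is a sum of at most }h+8Qr+Q+10\text{ elements of }A.\tag{8}$$

Now let $0\le x<Q^J$. Suppose first that some checkpoint $j$ satisfies $10b_j\le x$, and take the largest one. Either $j+r\ge J$, or $x<10b_{j+r}<Q^{j+r+3}$. In both cases $x<Q^{j'}$, where $j'=\min(J,j+r+3)$. Apply (2) to $x-10b_j$. This writes $x$ as a sum of at most $2Q(r+3)$ elements of $A$ and an integer covered by (8).

If there is no such checkpoint, then similarly $x<Q^{\min(J,2r+3)}$. Greedy division down to $b_0=1$ then uses at most $2Q(2r+3)$ summands.

In each case at most $h+O(Qr)$ summands suffice. By (5), this proves (b), and with it Proposition 4. ∎

## 4. Proof of Theorem 1 when $k\le\exp(h^4)$

### Case 1: $h\ge2k$

Put $h_0=h-\lceil2C_1(h/k)\log k\rceil$. For large $k$ we have $h_0\ge h/2\ge k$. Parts (a) and (b) of Proposition 4, applied to $(h_0,k)$, give $n(h,k)+1\ge B(h_0,k)$. This suffices, because
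$$\frac{B(h,k)}{B(h_0,k)}=\prod_{i=h_0+1}^h\Big(1+\frac ki\Big)\le\exp\frac{2k(h-h_0)}{h}=k^{O(1)}.$$

### Case 2: $h<2k$ and $k\le\exp(h^4)$

Here $h/2<m\le h$. A wasted summand costs a factor of about $k/h$, which may be too large. We therefore make each additional summand extend the range by such a factor.

Put $q=4\lceil k/h\rceil$, so that $q\ge4$ and $4k/h\le q\le8k/h$. Put $\alpha=h^{-C_1}/(6h)$, and let $r=O(\log h)$ be the least integer with $\alpha(3/2)^r>h^6$. Define
$$R=r+3+\lceil5C_1\log h\rceil,\qquad h_0=h-R,\qquad k_0=k-9qR.$$
For large $h$ we have $h_0\ge h/2$, $k_0\ge k/2$, $h_0/k_0\le4$ and $k_0\le\exp(h_0^5)$. Proposition 4, applied to $(h_0,k_0)$, gives a set $A$ and a number $Y\ge B(h_0,k_0)$ such that:

- $|A|\le k_0+q$;
- every integer in $[0,Y)$ is a sum of at most $h_0+5C_1\log h$ elements of $A$;
- some set $S\subseteq[0,2hY]$ with $|S|\ge h^{-C_1}Y$ consists of sums of at most $h_0$ elements of $A$.

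In particular, $Y\le h^{C_1}(k+1)^h$.

Let $b_0=\lceil Y\rceil$. Some interval of $b_0$ consecutive integers contains a set $T_0\subseteq S$ with $|T_0|\ge|S|/(3h)\ge\alpha b_0$. Apply Lemma 3 repeatedly, with $X=Yq,Yq^2,\dots$, to obtain sets $T_i$ and integers $b_i\in[Yq^i,2Yq^i)$ for $i<R$.

For large $h$ we have $\log b_r\le h^6$ and $2hY\le b_r$. So (3) gives $\delta(T_r,b_r)<1/b_r$ and $T_r\subseteq[0,9b_r]$. In particular, $T_r$ meets every class modulo $b_r$.

Let
$$A'=A\cup\{ub_i:1\le u\le8q,\ 0\le i<R\}.$$
Then $|A'|\le k$. Since $4b_{i+1}/b_i\le8q$, each element of $T_r$ is a sum of at most $h_0+r$ elements of $A'$. We claim that every integer $0\le x<Yq^R$ is a sum of at most $h$ elements of $A'$.

Suppose $x\ge9b_r$. Apply (2) to $x-9b_r$ with $j=r$ and $j'=R$, leaving a remainder $x_0<b_r$. Write $x_0+9b_r=t+zb_r$ with $t\in T_r$ and $0\le z\le9$. Then
$$x=t+\sum_{i=r}^{R-1}u_ib_i,\qquad 0\le u_i\le2q+9\le8q.$$
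This uses at most $(h_0+r)+(R-r)=h$ elements of $A'$.

Suppose instead that $x<9b_r$, so that $x<Yq^{r+3}$. Apply (2) with $j=0$ and $j'=r+3$. This uses at most $r+3$ elements of $A'$ and leaves a remainder at most $b_0-1<Y$. The total number of summands is at most $r+3+h_0+5C_1\log h\le h$.

Hence $n(h,k)+1\ge q^RB(h_0,k_0)$. On the other hand,
$$\frac{B(h,k)}{B(h_0,k)}\le\Big(1+\frac{2k}{h}\Big)^R\le q^R,\qquad \frac{B(h_0,k)}{B(h_0,k_0)}\le\Big(1+\frac{2h}{k}\Big)^{9qR}\le e^{144R}.$$
Therefore $n(h,k)+1\ge e^{-144R}B(h,k)\ge m^{-O(1)}B(h,k)$. ∎

## 5. Many denominations

### 5.1. Dilation and perturbation

In a $d$-dimensional vector space, any $d$ lines in general position span the space. The next lemma gives a cyclic analogue. We perturb the lattice $t\mathbb Z^d$ so that its quotient becomes cyclic, while keeping control of the covering radius of a cube in many coordinate systems at once.

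**Lemma 6.** *Let $2\le d\le s$, and put $\Delta=s!$ and $K=d\Delta(s+1)^{2d}$. Let $t>K$ be an integer coprime to $\Delta$. There are sets $P_1,\dots,P_s\subseteq\mathbb Z/t^d\mathbb Z$, with $P_i=-P_i$ and $|P_i|\le t+K+1$, such that*
$$\sum_{i\in I}P_i=\mathbb Z/t^d\mathbb Z\qquad\text{for every } I\subseteq\{1,\dots,s\}\text{ with }|I|=d.$$

*Proof.* Let $H$ be the shift matrix, with $He_j=e_{j+1}$ for $j<d$ and $He_d=0$. The homomorphism
$$\phi:\mathbb Z^d\to\mathbb Z/t^d\mathbb Z,\qquad \phi(z)=\sum_{j=1}^dz_jt^{j-1}\Delta^{d-j},$$
vanishes on $(t\,\mathrm{Id}-\Delta H)\mathbb Z^d$. Put $v_i=(1,i,\dots,i^{d-1})^{\mathsf T}$ and
$$P_i=\{u\phi(v_i):u\in\mathbb Z,\ |u|\le(t+K)/2\}.$$

Fix $I$, and let $V$ be the matrix with columns $v_i$, $i\in I$. The rows of $V^{-1}$ are the coefficient vectors of the Lagrange polynomials
$$\prod_{j\in I\setminus\{i\}}\frac{X-j}{i-j}.$$
The denominator divides $(i-1)!\,(s-i)!$, which divides $\Delta$. So $\Delta V^{-1}$ is integral. In the maximum row sum norm, $\|V^{-1}\|\le(s+1)^{d-1}$ and $\|V\|\le ds^{d-1}$. Hence $\Gamma=\Delta V^{-1}HV$ is integral and $\|\Gamma\|\le K$.

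Consider the homomorphism $\psi(u)=\phi(Vu)$ on $\mathbb Z^d$. It is onto, because $\psi(\Delta V^{-1}e_1)=\Delta^d$ is a unit. It vanishes on $(t\,\mathrm{Id}-\Gamma)\mathbb Z^d$, because
$$V(t\,\mathrm{Id}-\Gamma)=(t\,\mathrm{Id}-\Delta H)V.$$
This lattice has full rank since $t>K$. Every $u\in\mathbb Z^d$ is therefore congruent modulo this lattice to an integer point of
$$(t\,\mathrm{Id}-\Gamma)\big[-\tfrac12,\tfrac12\big]^d\subseteq\big[-\tfrac{t+K}2,\tfrac{t+K}2\big]^d.$$
So $\psi$ maps the integer points of this cube onto the whole group, as required. ∎

### 5.2. A small auxiliary group

**Lemma 7.** *Let $d$ be sufficiently large and $s=d^3+d^2$. There is an integer $w$, of either prescribed parity, with*
$$\frac{(2s)^d}{d!\,d\log d}\ll w\le d^{4d},$$
*and there are $g_1,\dots,g_s\in\mathbb Z/w\mathbb Z$, such that every element of $\mathbb Z/w\mathbb Z$ has the form $\sum_{i\in I}\pm g_i$ with $|I|=d$.*

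*Proof.* Put $W=2^{d-1}\binom{d^3}{d-1}$ and $\lambda=d/(20\log d)\ge2$. Choose $w\in[\lambda W/2,\lambda W]$ of the prescribed parity. The stated bounds on $w$ follow from
$$\frac{2^dd^{3d}}{4d^2\,d!}\le W\le(2d^3)^{d-1},\qquad s^d\le e\,d^{3d}.$$

Choose $g_1,\dots,g_{d^3}$ independently and uniformly. There are $W$ formal signed sums of these elements with $d-1$ distinct indices. Two different formal sums agree with probability at most $2/w$, since their difference has a coefficient in $\{\pm1,\pm2\}$. The expected number of ordered agreeing pairs is thus at most $W+2W^2/w\le3W$. By Cauchy–Schwarz, for some choice the set $\Sigma$ of values satisfies $|\Sigma|\ge W/3\ge w/(3\lambda)$.

Now choose the remaining $d^2$ elements $g_i$ independently and uniformly. The expected number of residues lying in none of the corresponding translates $\Sigma+g_i$ is at most
$$w\exp\big(-d^2/(3\lambda)\big)\le d^{4d-20d/3}<1.$$
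So some choice covers every residue. ∎

### 5.3. Proof of Theorem 2(i)

Write $d$ for the diameter, and let $k\ge\exp(d^4)$. Take $s$, $w$ and $g_i$ from Lemma 7, with $w\not\equiv k\pmod2$. Take $\Delta$ and $K$ from Lemma 6.

Let $t$ be the largest integer with $t\equiv1\pmod{w\Delta}$ and $2s(t+K+1)\le k$. Both $K$ and $w\Delta$ are $\exp(O(d^3\log d))$. So for large $d$,
$$t\ge\Big(1-\frac1d\Big)\frac{k}{2s}>K.$$
The group $G=\mathbb Z/t^d\mathbb Z\times\mathbb Z/w\mathbb Z$ is cyclic, of order
$$M=wt^d\gg\frac{k^d}{d!\,d\log d}.$$

The set $D=\bigcup_{i=1}^sP_i\times\{g_i,-g_i\}$ is symmetric and has at most $k$ elements. Given $(x,y)\in G$, use Lemma 7 to write $y=\sum_{i\in I}\pm g_i$ with $|I|=d$. Then use Lemma 6 to write $x=\sum_{i\in I}x_i$ with $x_i\in P_i$. This shows that every element of $G$ is a sum of $d$ elements of $D$.

To make the degree exactly $k$, delete $0$ from $D$. If $k$ is odd, then $M$ is even, and we include the element of order two. If $k$ is even, then $M$ is odd, and there is no such element. In either case, we then add pairs $\{g,-g\}$ until there are $k$ generators. ∎

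### 5.4. Proof of Theorem 2(ii), and completion of Theorem 1

Let $k\ge\exp(h^4)$, and put $d=h-1$ and $q=\lfloor k/h\rfloor$. Then $k-2q\ge(1-2/h)k\ge\exp(d^4)$. By part (i), there is an integer
$$M\gg\frac{k^{h-1}}{(h-1)!\,h\log h}$$
and a set $A_1\subseteq\{1,\dots,M-1\}$ of size $k-2q$ whose sums of at most $d$ elements meet every class modulo $M$. By counting, $M\le k^{h-1}$.

These sums lie in $[0,dM)$. So every integer in $[dM,qM]$ is such a sum plus one element of $A_2=\{M,2M,\dots,qM\}$.

It remains to represent the integers below $dM$. By (1) and $k\ge\exp(h^4)$,
$$n(h,q)+1\ge\Big(\frac qh\Big)^h\ge\Big(\frac{k}{2h^2}\Big)^h\ge hk^{h-1}>dM.$$
So some set $A_3$ of $q$ positive integers represents all of them with at most $h$ summands.

The set $A_1\cup A_2\cup A_3$ has at most $k$ elements. Hence
$$n(h,k)\ge qM\gg\frac{1}{h\log h}\cdot\frac{k^h}{h!},$$
which proves Theorem 2(ii).

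In this range $B(h,k)\le(k+h)^h/h!\le2k^h/h!$. So Theorem 1 holds for $k\ge\exp(h^4)$. Together with Section 4, this completes its proof. ∎
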